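\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Domains with the same perimeters of billiard polygons]{Families of non-isometric domains with the same perimeters of all simple billiard polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buhovsky and Kaloshin found two non-isometric strictly convex domains which share the Marvizi--Melrose invariants and the perimeters of one sequence of periodic orbits. We show that arbitrarily $C^\infty$-close to any strictly convex domain there are smooth families of pairwise non-isometric domains, with any number of parameters, along which every simple billiard $q$-gon keeps its perimeter, for every $q\geqslant2$. The whole length spectrum can be kept fixed as well, up to any given length smaller than twice the length of the boundary.
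\end{abstract}
\maketitle

In this paper a \emph{domain} is a bounded convex set $\Omega\subset\R^2$ whose boundary is $C^\infty$ and has positive curvature $\kappa$. Its \emph{length spectrum} $\mathcal L(\Omega)$ consists of the positive integer multiples of $|\partial\Omega|$ and of the lengths of periodic billiard orbits. The singularities of the wave trace of $\Omega$ at positive times lie in $\mathcal L(\Omega)$, see \cite{AM}. Thus the question of Kac \cite{Kac}, whether the Laplace spectrum determines $\Omega$, has a dynamical companion: how much of the shape is recorded in the lengths of periodic orbits?

The best understood orbits are the \emph{simple billiard $q$-gons}, $q\geqslant2$, which have $q$ bounces and go once around the boundary. Write $L_q$ and $l_q$ for the largest and the smallest of their perimeters. Marvizi and Melrose \cite{MM} proved the following.

\begin{theorem*}
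As $q\to\infty$, the sequences $L_q$ and $l_q$ have a common asymptotic expansion $\sum_{k\geqslant0}\ell_kq^{-2k}$.
\end{theorem*}

Buhovsky and Kaloshin \cite{BK} showed that the \emph{Marvizi--Melrose invariants} $\ell_k$ do not determine the domain. By gluing the same arcs in two different orders, they obtained two non-isometric domains which, for some sequence $q_n\to\infty$, carry a pair of simple $q_n$-gons of equal perimeter. Vig \cite[Example 1.4]{V} gave one-parameter families with constant $\ell_k$. Li \cite{Li} deformed the standard map while keeping the actions of a lacunary sequence of periodic orbits, and asked \cite[Question 1]{Li} whether a billiard table can be deformed while keeping the lengths of infinitely many periodic orbits which accumulate, for instance, on the boundary.

In the other direction, De Simoi, Kaloshin and Wei \cite{DKW} proved that axially symmetric domains near a disc admit no nontrivial deformation within this class which preserves the length spectrum; see \cite{FKS} for domains near an ellipse. The only lengths used in \cite{DKW} are those of the boundary and of one simple $q$-gon for each $q$. One is led to ask:
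\medskip

{\it Do the exact perimeters of all simple billiard polygons determine a domain, or at least prevent it from being deformed?}
\medskip

\noindent We show that they do neither. Call a periodic orbit \emph{non-degenerate} if it is a non-degenerate critical point of the length of inscribed polygons or, equivalently, if $1$ is not an eigenvalue of its linearized Poincar\'e map.

\begin{theorem}\label{thm:main}
Let $\Omega$ be any domain, let $d\geqslant1$ and let $L<2|\partial\Omega|$. Every $C^\infty$-neighbourhood of $\Omega$ contains a $C^\infty$ family $\Omega_t$, $t\in[-1,1]^d$, of pairwise non-isometric domains with the following properties.
\begin{enumerate}
\item For every $q\geqslant2$, the simple billiard $q$-gons of $\Omega_t$ are non-degenerate and form finitely many smooth families, and each of them has perimeter independent of $t$. In particular, all $L_q$, all $l_q$ and all Marvizi--Melrose invariants are independent of $t$.
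\item The set $\mathcal L(\Omega_t)\cap[0,L]$, with multiplicities, is independent of $t$.
\end{enumerate}
\end{theorem}

This contains the theorem of \cite{BK} and answers the question of Li for orbits accumulating on the boundary. It also shows that the symmetry assumption in \cite{DKW} cannot be removed by an argument which uses only the lengths of simple polygons, however close to a disc the domains are.

One cannot require in general that the family pass through $\Omega$ itself. Indeed, $\ell_0=|\partial\Omega|$ and $\ell_1=-\frac1{24}(\int\kappa^{2/3}ds)^3$ already single out a disc, by H\"older's inequality. Our method does not reach $L\geqslant2|\partial\Omega|$, so rigidity of the full length spectrum is not decided here. Neither is the analytic case, for which see \cite{FKT}: our domains are not analytic.

We do not use gluing. The starting point is the principle, taken from \cite{ADK,DKW}, that simple $q$-gons respond mainly to the Fourier modes of order $q,2q,3q,\dots$ in the Lazutkin parameter \cite{La}. As in \cite{Li}, such modes are then adjusted by a contraction argument. We make the Fourier coefficients of $\log\kappa$ decay barely faster than every power. Then for large $q$ there are exactly two simple $q$-gons. The difference of their perimeters is controlled by the modulus of mode $q$. Their sum, after a truncated Marvizi--Melrose series is subtracted, is controlled by the phase of mode $2q$. The series itself is controlled by the phases of modes $3p$, with $p$ prime. Infinitely many phases remain free, and these produce the deformation.

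\section{Construction of families of domains with the same perimeters of simple billiard polygons}

We state the lemmas as they are needed and prove them in Sections \ref{s:close}--\ref{s:eq}. Let $\T=\R/\Z$, $e_m(x)=e^{2\pi\ii mx}$ and $\la m\ra=\max(1,|m|)$. For $u=\sum\hat u(m)e_m$ put
\[
u_{\leqslant M}=\sum_{|m|\leqslant M}\hat u(m)e_m,\qquad \|u\|_r=\sup_m\la m\ra^r|\hat u(m)|.
\]
Functions are smooth and real unless we say otherwise. To $u\in C^\infty(\T)$ we attach the curve
\[
\gamma_u(x)=\int_0^xe^{-2u+\ii\phi_u},\qquad\text{where}\quad\phi_u(x)=\int_0^xe^u .
\]
Its curvature is $e^{3u}$ and $dx=\kappa^{2/3}ds$, so $x$ is the Lazutkin parameter. Call $u$ \emph{closed} if $\phi_u(1)=2\pi$ and $\gamma_u(1)=0$. Then $\gamma_u$ bounds a domain $\Omega_u$. Every domain is similar to some $\Omega_u$, and $\Omega_u$ is isometric to $\Omega_{\tilde u}$ exactly when $\tilde u(x)=u(\pm x+c)$.

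\begin{lemma}\label{lm:close}
Let $u_0$ be closed.
\begin{enumerate}
\item There are a three-dimensional space $Z$ of trigonometric polynomials and a smooth map $\mathcal C$, defined on a $C^0$-neighbourhood of $u_0$ and having bounded derivatives of each order, such that $\mathcal C(u)$ is closed, $\mathcal C(u)-u\in Z$, and $\mathcal C(u)=u$ for closed $u$.
\item For every $Q$ there are arbitrarily small trigonometric polynomials $g$, of bounded degree, such that $u_0+g$ is closed and all its simple billiard $q$-gons with $q<Q$ are non-degenerate.
\end{enumerate}
\end{lemma}

For any $u$, closed or not, let $D_u(x,x')$ be $24$ times the difference between the lengths of the arc and of the chord joining $\gamma_u(x)$ to $\gamma_u(x')$. Both lengths are given the sign of $x'-x$, so $D_u$ is antisymmetric. Write a configuration $(x_k)$ with $x_{k+q}=x_k+1$ as
\[
x_k=\theta+\frac kq+\zeta_k,\qquad x_{k+1}-x_k=\frac{1+\eta_k}q,\qquad
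\sum_{k=0}^{q-1}\zeta_k=\sum_{k=0}^{q-1}\eta_k=0 .
\]
It is determined by $(\theta,\eta)$. Its \emph{action} is $q^2\sum_{k=0}^{q-1}D_u(x_k,x_{k+1})$.

\begin{lemma}\label{lm:red}
Let $u$ range over a bounded subset of $C^{n+5}$, $n\geqslant0$. The following holds for all $q$ which are large in terms of the $C^5$ bound (and of $L$ in part (3)).
\begin{enumerate}
\item For each $\theta$, the action has exactly one critical point $\eta(u,\theta)$ with respect to $\eta$ in the ball $\|\eta\|_\infty\leqslant1/4$. The critical value $A_q(u,\theta)$ is $1/q$-periodic in $\theta$. The derivatives of $A_q$ and of $q^2\eta$ in $(u,\theta)$ of orders $0,\dots,n$ are bounded uniformly in $q$.
\item For closed $u$, the simple billiard $q$-gons correspond bijectively to the critical points of $A_q(u,\cdot)$ modulo $1/q$. The correspondence preserves non-degeneracy, and the perimeter equals $|\partial\Omega_u|-A_q/(24q^2)$.
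\item For closed $u$, a periodic orbit with $q$ bounces and length at most $L$ is either simple or has length at least $2|\partial\Omega_u|-O(q^{-2})$.
\end{enumerate}
\end{lemma}

The next lemma describes $A_q$ with an error smaller than the Fourier coefficients of $u$ near frequency $q$. The functionals $J_k$ in it are normalized Marvizi--Melrose invariants.

\begin{lemma}\label{lm:exp}
There are smooth functionals $J_0=1,J_1,J_2,\dots$ on $C^\infty(\T)$ with the following property. Given $\ell$, let $r$ be a large enough integer, let $K\geqslant3r$ and $B>0$. There is $C=C(\ell,r,K,B)$ such that for $q\geqslant C$ and $q^{2/3}\leqslant M\leqslant q^{3/4}$ the remainder in
\[
A_q\Big(u,\frac{\vartheta}{2\pi q}\Big)=\sum_{k=0}^K\frac{J_k(u_{\leqslant M})}{q^{2k}}
-\frac{18}{\pi^2}\sum_{j\neq0}\frac{\hat u(jq)}{j^2}e^{\ii j\vartheta}+E_q(u,\vartheta)
\]
satisfies
\[
\big|\partial_\vartheta^ad^nE_q(u_0,\vartheta)[u_1,\dots,u_n]\big|
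\leqslant Cq^{-5r/4}+\frac Cq\sum_{j\geqslant1}j^{\ell+1}\max_{0\leqslant b\leqslant n}\ \sup_{|m|\geqslant jq/2}|\hat u_b(m)|
\]
whenever $a+n\leqslant\ell$ and $\|u_0\|_r,\dots,\|u_n\|_r\leqslant B$.
\end{lemma}

We now prescribe the size of the Fourier coefficients. Take integers $T_1\geqslant4$ and $T_r\geqslant T_{r-1}^2$, to be chosen later, and put
\[
\epsilon_m=\prod_{r\geqslant1}\min\big(1,T_r/\la m\ra\big),\qquad r(m)=\#\{r:T_r\leqslant m\}.
\]
For $m\geqslant1$ and every $r$ we have $\epsilon_m\leqslant T_1\cdots T_r\,m^{-r}$, with equality for $r=r(m)$. Hence $\epsilon_m$ decays faster than any power, and for $m,m'\geqslant1$
\begin{equation}\label{eq:eps}
\epsilon_m\geqslant m^{-r(m)},\qquad
\frac{\epsilon_{m'}}{\epsilon_m}\leqslant\Big(\frac m{m'}\Big)^{r(m)},\qquad
\frac{\epsilon_{jm}}{\epsilon_m}\geqslant j^{-r(m)-1}\quad(j=2,3).
\end{equation}

\begin{lemma}\label{lm:inc}
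For each $k\geqslant1$ there is $c_k\neq0$ with the following property. If $u$ is complex-valued and $|\hat u(n)|\leqslant B\la n\ra^{1/2}\epsilon_n$ for all $n$, then for $m\geqslant1$ with $r(m)\leqslant r$
\[
\big|J_k(u_{\leqslant m})-J_k(u_{\leqslant m-1})-2c_k(2\pi m)^{2k}\hat u(m)\hat u(-m)\big|\leqslant Cm^{2k}\epsilon_m^2 .
\]
Here $J_k$ is extended holomorphically, and $C$ depends only on $k$, $r$, $B$, $T_1$, $T_2$, $T_3$.
\end{lemma}

Let $N_i=2^{i^2}$ and $K_i=3r(N_i)$. Let $W_i$ be the set of primes in $(N_i/2,N_i]$ and $W=\bigcup W_i$. Put $\lambda_m=\sqrt m$ for $m\in W$ and $\lambda_m=1$ otherwise. We use primes so that the enlarged modes are not proper multiples of any period. Given $B\geqslant2$ and $Q=N_I+1$, let $\cU$ be the set of real $u$ such that
\begin{align*}
|\hat u(m)|&\leqslant B\epsilon_m&&\text{for }|m|<Q,\\
\hat u(m)&=\epsilon_m(\lambda_m+\rho_m)e^{\ii\varphi_m},\quad \rho_m\in[-\tfrac14,\tfrac14],\ \varphi_m\in\R&&\text{for }m\geqslant Q .
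\end{align*}
It is compact in $C^\infty$. For $q\geqslant Q$ define
\[
\alpha_q=(1+\rho_{2q})\cos(\varphi_{2q}-2\varphi_q),\qquad
\beta_q=(1+\rho_{3q})\cos(\varphi_{3q}-3\varphi_q).
\]
Our unknowns are $\rho_q$ and $\alpha_q$ for all $q\geqslant Q$, and $\beta_p$ for $p\in W$, $p\geqslant Q$. We list them as $y=(y_a)$, and write $|a|$ for the subscript $q$ or $p$ of the unknown $y_a$.

For smooth functions $f_a$ on $\cU$, the notation $f_a=\cO(\delta_a)$ means the following. For all integers $n,S\geqslant0$ there is $C$, independent of $Q$, such that
\begin{equation}\label{eq:O}
|d^nf_a(u)[u_1,\dots,u_n]|\leqslant C\delta_a|a|^{nS}
\quad\text{if}\quad |a|\geqslant C,\ \ |\hat u_b(m)|\leqslant\epsilon_m\la m\ra^S\ \text{ for all }b,m .
\end{equation}
If $f_a$ also depends on $\vartheta$, we ask the same of each of its $\vartheta$-derivatives.

\begin{lemma}\label{lm:eq}
Given $B$ and $T_1$, one can choose $T_2,T_3,\dots$ so that the following holds for all large $Q=N_I+1$. For $u\in\cU$ and $q\geqslant Q$, the function $A_q(u,\cdot)$ has exactly two critical points modulo $1/q$, both non-degenerate. Moreover, there are smooth functions $F_a$ on $\cU$ such that
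\begin{enumerate}
\item $F_a=y_a+\cO(\delta_a)$, where $\delta_a=r(3/4)^r$ with $r=r(|a|)$;
\item the numbers $F_a(u)$, together with the finitely many numbers $J_k(u_{\leqslant N_i})$, $i\leqslant I$, $k\leqslant K_i$, determine both critical values of $A_q(u,\cdot)$ for all $q\geqslant Q$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{The initial domain.} By \cite{PS}, for a $C^\infty$-residual set of domains no periodic orbit has a root of unity as an eigenvalue of its linearized Poincar\'e map. After a small perturbation and a rescaling we may assume that $\Omega=\Omega_{\bar u}$ is such a domain. By Lemma \ref{lm:red}(3), there are $Q_0$ and a neighbourhood $\mathcal N$ of $\bar u$, contained in the prescribed one, in which every periodic orbit of length at most $L$ with more than $Q_0$ bounces is simple.

Periodic orbits with a bounded number of bounces stay uniformly away from the tangential directions, since otherwise they could not close up. So, if they are all non-degenerate, they are finite in number, they continue smoothly to nearby domains, and no new ones appear. We shrink $\mathcal N$ so that this applies throughout $\mathcal N$ to the orbits with at most $Q_0$ bounces.

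Take $\mathcal C$ and $Z$ from Lemma \ref{lm:close}, applied to $\bar u$. Applying $\mathcal C$ to a long Fourier sum of $\bar u$, we get a closed trigonometric polynomial $u_0\in\mathcal N$ in the domain of $\mathcal C$. Let $B=\|u_0\|_0+2$, let $T_1$ exceed the degrees of $u_0$ and of the elements of $Z$, and choose the other $T_r$ by Lemma \ref{lm:eq}.

Given $y$ with $\|y\|_\infty\leqslant1/4$, we define phases by
\begin{equation}\label{eq:phase}
\varphi_{2q}=2\varphi_q+\arccos\frac{\alpha_q}{1+\rho_{2q}},\qquad
\varphi_{3p}=3\varphi_p+\arccos\frac{\beta_p}{1+\rho_{3p}}
\end{equation}
for $q,p\geqslant Q$, $p\in W$. The phases $\varphi_m$, $m\geqslant Q$, which do not occur on the left are called \emph{free}. Together with $y$ they determine the \emph{tail} $\sum_{|m|\geqslant Q}\hat u(m)e_m$. As $Q\to\infty$, tails tend to zero in $C^\infty$ uniformly.

Let $Q$ be large. Add to $u_0$ a tail with $y=0$, apply $\mathcal C$, and perturb the result very slightly by Lemma \ref{lm:close}(2). We get a closed $u_*\in\cU$ whose simple $q$-gons with $q<Q$ are non-degenerate. Only finitely many Fourier coefficients were perturbed, so the tail of $u_*$ is still of the form above, for some $y_*$ with $\|y_*\|_\infty\leqslant1/8$.

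Consider the following smooth functions of a closed $u$ near $u_*$: the length of the boundary, the lengths of the orbits with at most $Q_0$ bounces, the perimeters of the simple $q$-gons with $q<Q$, and the numbers $J_k(u_{\leqslant N_i})$ with $i\leqslant I$, $k\leqslant K_i$. Call them the \emph{remaining quantities}, and let $d_0$ be their number.

Fix $d+d_0$ distinct powers of $5$ greater than $Q$. Their phases are free. For $t\in\R^{d+d_0}$, add the components of $t$ to these phases of $u_*$. Keep the other free phases and the modes $|m|<Q$ of $u_*$, form the tail with parameters $y$, and apply $\mathcal C$. This defines a closed function $u(y,t)$. It lies in $\cU\cap\mathcal N$ if $Q$ was large and the perturbation small.

\smallskip
\emph{Solving the equations.} Put $G_a(y,t)=F_a(u(y,t))-y_a$. Let $S\geqslant2$, and differentiate $n\geqslant1$ times in directions with $|\dot y_a|\leqslant|a|^S$, $|\dot t|\leqslant1$. Since $2<2^S$, iterating \eqref{eq:phase} shows that the derivative of $\varphi_m$ is $O(m^{nS})$. The phases $\varphi_p$, $p\in W$, do not move, and $\mathcal C$ changes only modes below $T_1$. So the derivative of the $m$-th Fourier coefficient of $u(y,t)$ is $O(\epsilon_m\la m\ra^{nS})$, uniformly in $Q$. Since $\delta_a\to0$, Lemma \ref{lm:eq}(1) shows that, if $Q$ was chosen large enough,
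\begin{equation}\label{eq:contr}
|G_a|\leqslant\frac1{20},\qquad\sum_b\Big|\frac{\partial G_a}{\partial y_b}\Big|\,|b|^2\leqslant\frac14|a|^2\qquad\text{for all }a .
\end{equation}
With $Q$ now fixed, it also shows that for every $S\geqslant2$
\begin{equation}\label{eq:S}
\sum_b\Big|\frac{\partial G_a}{\partial y_b}\Big|\,|b|^S\leqslant C_S\,\delta_a|a|^S ,
\end{equation}
and that each derivative of $G_a$ in $(y,t)$, taken in directions of polynomial growth, grows at most polynomially in $|a|$. The finitely many indices left out in \eqref{eq:O} are covered by compactness of $\cU$.

We want $F_a(u(y,t))=F_a(u_*)$ for all $a$, that is,
\begin{equation}\label{eq:fix}
y=y_*+G(y_*,0)-G(y,t).
\end{equation}
First keep only the equations and unknowns with $|a|\leqslant N$, and freeze the other unknowns at $y_*$. By \eqref{eq:contr}, the right side maps the cube $\|y\|_\infty\leqslant1/4$ into its interior and contracts the norm $\max|y_a|/|a|^2$. So there is a unique solution $y^N(t)$. It is smooth in $t$, and $y^N(0)=y_*$.

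Given $S\geqslant2$, put $w_a=|a|^S+\Gamma|a|^2$. As $C_S\delta_a\leqslant1/2$ for all but finitely many $a$, \eqref{eq:contr} and \eqref{eq:S} give $\sum_b|\partial G_a/\partial y_b|w_b\leqslant w_a/2$ for large $\Gamma$. Therefore the inverse of the truncated matrix $\mathrm{Id}+\partial_yG$ is bounded in the norm $\max|y_a|/|a|^S$, uniformly in $N$ and $t$.

Differentiating \eqref{eq:fix}, we express $(\mathrm{Id}+\partial_yG)\partial_t^ny^N$ through derivatives of $G$ applied to derivatives of $y^N$ of lower order. By induction, $|\partial_t^ny_a^N|\leqslant C_n|a|^{S_n}$ with $C_n,S_n$ independent of $N$. The Arzel\`a--Ascoli theorem gives a coordinatewise limit $y(t)$ of a subsequence, with the same bounds. Coordinatewise convergence of $y$ implies $C^\infty$ convergence of $u(y,t)$, so $y(t)$ solves \eqref{eq:fix}. Each $t$-derivative of $u_t:=u(y(t),t)$ has Fourier coefficients bounded by $\epsilon_m$ times a polynomial in $m$. Thus $u_t(x)$ is $C^\infty$ in $(t,x)$. At $t=0$ it equals $u_*$.

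\smallskip
\emph{Conclusion.} On a small ball around $t=0$, the remaining quantities of $u_t$ define a smooth map from $\R^{d+d_0}$ to $\R^{d_0}$. Near a point of the ball where its rank is maximal, the rank is constant. Hence one of its level sets contains an embedded $d$-dimensional cube. On this cube the remaining quantities and all $F_a(u_t)$ are constant. By Lemmas \ref{lm:eq} and \ref{lm:red}(2), so are the perimeters of the simple $q$-gons with $q\geqslant Q$. This proves (1), and (2) follows from the choice of $Q_0$.

Finally, suppose that $u_t(x)=u_{t'}(\pm x+c)$. Translations preserve the number $\sin(\varphi_{2q}-2\varphi_q)$, reflections change its sign, and it is positive by \eqref{eq:phase}. So the sign is $+$. The phases at two different primes in $W$ are the same for $t$ and $t'$, which forces $c\in\Z$. Hence $u_t=u_{t'}$ and, the parameters being small, $t=t'$.
\end{proof}

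\begin{remark}
Any finite collection of smooth functionals of the domain can be added to the remaining quantities. For example, the $\Omega_t$ can be given the same area.
\end{remark}

\subsection{A proof of Lemma \ref{lm:close}}\label{s:close}
Regard $\gamma=\gamma_{u_0}$ also as a function of the angle $\phi$, so that $\gamma_\phi=\varrho e^{\ii\phi}$ with $\varrho=1/\kappa$. Integration by parts shows that the differential of $u\mapsto(\phi_u(1),\gamma_u(1))$ at $u_0$ is
\[
g\mapsto\Big(\int_\T ge^{u_0}dx,\ -\int_\T ge^{u_0}(2\gamma_\phi+\ii\gamma)\,dx\Big).
\]
If it were not onto $\R\times\C$, then $\re\big(b(2\gamma_\phi+\ii\gamma)\big)$ would be constant for some $b\in\C$ with $|b|=1$. Its $\phi$-derivative is $\re\big(be^{\ii\phi}(2\varrho_\phi+3\ii\varrho)\big)$, which equals $-3\varrho\neq0$ where $be^{\ii\phi}=\ii$. So the differential is onto. By density it is invertible on some three-dimensional space $Z$ of trigonometric polynomials, and the implicit function theorem gives (1).

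For (2), let $\Lambda(u,x)=\sum_k|\gamma_u(x_{k+1})-\gamma_u(x_k)|$ and consider the map
\[
(u,x)\mapsto\big(\phi_u(1)-2\pi,\ \gamma_u(1),\ \nabla_x\Lambda\big).
\]
It is a submersion at $(u_0,x)$ for each simple billiard $q$-gon $x$. Indeed, one can deform the closed curve near one vertex, keeping the vertex and turning the tangent there, and then rescale and reparametrize. This changes the corresponding component of $\nabla_x\Lambda$ at a non-zero rate, and all other components of the map stay zero. Together with the first paragraph, this gives surjectivity.

The simple polygons with $q<Q$ form a compact set. So the maps remain submersions near this set when $u-u_0$ is restricted to small trigonometric polynomials of some fixed large degree. Sard's theorem, applied to the projections of their zero sets to the finite-dimensional manifold of such closed $u$, gives (2).\qed

\subsection{A proof of Lemma \ref{lm:red}}\label{s:red}
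For $f\in C([0,1],\C)$ and $z\in\C$ put $\Phi(\tau)=\int_0^\tau e^f$, $a=\int_0^1e^{-2f}$ and
\[
b=\int_0^1\!\!\int_0^1e^{-2f(\tau)-2f(\tau')}\,\frac{1-\cos\big(\sqrt z\,(\Phi(\tau)-\Phi(\tau'))\big)}z\,d\tau\,d\tau' .
\]
For $f(\tau)=u(x+h\tau)-u(x)$ and $z=h^2e^{2u(x)}$, the arc from $x$ to $x+h$ has length $he^{-2u(x)}a$ and the chord has length $he^{-2u(x)}\sqrt{a^2-zb}$. Hence
\begin{equation}\label{eq:D}
D_u(x,x+h)=h^3\cG(f,z),\qquad\cG(f,z)=\frac{24b}{a+\sqrt{a^2-zb}} .
\end{equation}
The function $\cG$ is holomorphic near $(0,0)$. For real $f$ we have $\cG(f,0)=12\min_c\int_0^1(\Phi-c)^2e^{-2f}$. This gives $\cG(0,0)=1$ and
\[
\partial_f\cG(0,0)[g]=\int_0^1\Psi g,\qquad\Psi(\tau)=3-36(\tau-\tfrac12)^2 .
\]
Note that
\begin{equation}\label{eq:Psi}
\int_0^1\Psi=\int_0^1\tau\Psi=0,\qquad\int_0^1\Psi e_j=-\frac{18}{\pi^2j^2}\quad(j\in\Z\setminus\{0\}).
\end{equation}
By Taylor's formula in $h$ we get $D_u(x,x+h)=h^3+h^5R(u,x,h)$ for small $h$, where $R$ has bounded derivatives up to order $n+2$.

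The action is therefore
\[
\frac1q\sum_k\Big((1+\eta_k)^3+q^{-2}(1+\eta_k)^5R\big(u,x_k,(1+\eta_k)/q\big)\Big).
\]
The vector $\zeta$ is obtained from $\eta$ by a matrix with entries $O(1/q)$. Let $\Pi$ denote subtraction of the mean, an operator of norm at most $2$ for $\|\cdot\|_\infty$. The equation for critical points in $\eta$ takes the form
\begin{equation}\label{eq:eta}
\eta=-\Pi\big(\tfrac12\eta^2+q^{-2}\mathcal R(u,\theta,\eta)\big).
\end{equation}
Here the square is taken componentwise, and $\mathcal R$ has derivatives up to order $n+1$ bounded in the sup norm, uniformly in $q$. For large $q$ the right side is a contraction of the ball $\|\eta\|_\infty\leqslant1/4$, with constant $\frac12+O(q^{-2})$, and the fixed point is $O(q^{-2})$. Differentiating the equation satisfied by $q^2\eta$ gives the bounds in (1). Uniqueness gives $x_k(\theta+1/q)=x_{k+1}(\theta)$, whence the periodicity.

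Let $u$ be closed, and consider a billiard orbit with steps $h_k=x_{k+1}-x_k$. If a step is small, the next one is comparable to it, because the curvature lies between two positive constants. The reflection law $\partial_2D_u(x_{k-1},x_k)+\partial_1D_u(x_k,x_{k+1})=0$ then gives $h_k=h_{k-1}(1+O(h_{k-1}^2))$. So if $h_0=O(1/q)$, then $h_k=h_0(1+O(1/q))$ for all $0\leqslant k\leqslant q$.

A simple $q$-gon has a step of size at most $1/q$, hence it has $\eta=O(1/q)$. Since the Hessian in $\eta$ is invertible by \eqref{eq:eta}, part (2) follows. An orbit as in (3) has a chord of length at most $L/q$, so with a suitable orientation all its steps are $O(1/q)$. If it winds $w$ times, its length is $w|\partial\Omega_u|-O(q^{-2})$. This proves (3).\qed

\subsection{A proof of Lemma \ref{lm:exp}}\label{s:exp}
\emph{The functionals $J_k$.} A \emph{monomial} is a product of factors $e^{2u},u',u'',\dots$. We give $e^{2u}$ weight $2$ and $u^{(j)}$ weight $j$. An \emph{expression of weight $j$} is a linear combination of products $P_0\int_\T P_1\cdots\int_\T P_n$, where the $P_b$ are monomials of total weight $j$. By \eqref{eq:D}, the coefficient of $h^{j+3}$ in the Taylor series of $D_u(x,x+h)$ is a combination of monomials of weight $j$.

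We look for a formal series $\xi=\mathrm{id}+\sum_{j\geqslant1}\omega^j\xi_j$, with periodic $\xi_j$ and $\xi(0)=0$, which is critical for
\[
\mathcal I(\xi,\omega)=\omega^{-3}\int_\T D_u\big(\xi(\theta),\xi(\theta+\omega)\big)\,d\theta .
\]
This means that
\begin{equation}\label{eq:EL}
\partial_2D_u\big(\xi(\theta-\omega),\xi(\theta)\big)+\partial_1D_u\big(\xi(\theta),\xi(\theta+\omega)\big)=0 .
\end{equation}
Use $\chi=\xi'\circ\xi^{-1}$ as the unknown. It is subject to $\int_\T1/\chi=1$, and $\xi(\theta+\omega)=\exp(\omega\chi\partial_x)x$ at $x=\xi(\theta)$. Thus
\[
\mathcal I=\int_\T\Big(\chi^2+\sum_{j\geqslant1}\omega^jH_j\Big)dx,
\]
where $H_j$ is a polynomial in $\chi,\chi',\dots,e^{2u},u',\dots$. It has weight $j$ if $\chi^{(n)}$ is given weight $n$. The constrained Euler--Lagrange equation reads
\[
2\chi^3+\chi^2\sum_{j\geqslant1}\omega^j\frac{\delta H_j}{\delta\chi}=\mu(\omega).
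\]
For $\chi=1+\sum\omega^j\chi_j$, the coefficient of $\omega^j$ expresses $6\chi_j-\mu_j$ through $\chi_1,\dots,\chi_{j-1}$, and the constraint fixes the constant $\mu_j$. So there is a unique solution, and by induction $\chi_j$ is an expression of weight $j$. Since $D_u$ is antisymmetric, $\mathcal I(\xi,\omega)$ is even in $\omega$ for fixed $\xi$, and hence the solution is even as well. We define $J_k$ by writing the critical value as $\sum_kJ_k(u)\omega^{2k}$. Then $J_0=1$, and $J_k$ is a combination of products of integrals of monomials, of total weight $2k$.

Now put $v=u_{\leqslant M}$. As in paradifferential calculus, we treat $v$ nonlinearly and $u-v$ to first order.

\smallskip
\emph{The low frequencies.} In this step $u$ may be complex, with $\|u\|_r\leqslant(\ell+1)B$. Let $\Sigma_b=\{|\im x|<b/M\}$. On $\Sigma_5$ the function $v$ is bounded with five derivatives, and each expression of weight $j\geqslant1$ in $v$ is $O(M^{j-1})$. For $\theta\in\Sigma_2$, the right side of \eqref{eq:eta} is a contraction of the complex ball $\|\eta\|_\infty\leqslant1/M$. So $A_q(v,\theta)$ is holomorphic in $(u,\theta)$, bounded, and $1/q$-periodic on $\Sigma_2$. On $\Sigma_1$ it therefore differs from its mean by $O(e^{-q/M})$.

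Write $1/\chi=1+\sum\omega^j\sigma_j$ for the formal solution attached to $v$. The $\sigma_j$ have weight $j$ and mean zero. Let $n'=2K+12$. For complex $|\omega|\leqslant c/M$, with $c$ small, the map $x\mapsto x+\sum_{j\leqslant n'}\omega^j\int_0^x\sigma_j$ is $O(|\omega|)$-close to the identity in $C^1(\Sigma_5)$. It has an inverse $\xi_\omega$ on $\Sigma_4$, which is equally close to the identity, is holomorphic in $\omega$, and agrees with the formal $\xi$ to order $n'$.

For $\xi_\omega$ and real $\theta$, the left side of \eqref{eq:EL} and the integral $\mathcal I$ are bounded holomorphic functions on $|\omega|\leqslant c/M$. By the Schwarz lemma, at $\omega=1/q$ the former is $O((M/q)^{n'})$ and the latter is $\sum_{k\leqslant K}J_k(v)q^{-2k}+O((M/q)^{2K})$.

The configuration $x_k=\xi_{1/q}(\theta+k/q)$ has coordinates $(\theta',\eta)$ with $\theta'\in\Sigma_1$ and $\eta=O(1/q)$. It solves \eqref{eq:eta} up to an error $O(q^3(M/q)^{n'})=O((M/q)^{2K})$. By the contraction property its action differs from $A_q(v,\theta')$ by an error of the same size. The average of this action over $\theta\in\T$ is $\mathcal I(\xi_{1/q},1/q)$. Since $(M/q)^{2K}\leqslant q^{-3r/2}$, we conclude that
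\begin{equation}\label{eq:low}
A_q(v,\theta)=\sum_{k\leqslant K}J_k(v)q^{-2k}+O(q^{-3r/2}),\qquad\theta\in\Sigma_1 .
\end{equation}
By Cauchy's estimates, the error obeys the same bound after the required differentiations in $u$ and $\vartheta=2\pi q\theta$.

\smallskip
\emph{The high frequencies.} Now $u$ and $\theta$ are real, and $c$ denotes constants depending only on $\ell$. Call a term \emph{negligible} if it is $O(M^{c-2r})$ together with the derivatives occurring in the lemma. For large $r$ such a term is $O(q^{-5r/4})$. In $C^{\ell+7}$ we have $u-v=O(M^{c-r})$ and $u-u_{\leqslant q^2}=O(M^{c-2r})$, and the same holds for the directions $u_b$. By Taylor's formula and Lemma \ref{lm:red}(1), up to negligible terms,
\begin{equation}\label{eq:lin}
A_q(u,\theta)-A_q(v,\theta)=\sum_{M<|m|\leqslant q^2}\hat u(m)\,dA_q(v,\theta)[e_m].
\end{equation}

Let $x_k$ be the critical configuration for $(v,\theta)$, and define the $1$-periodic function $a_m(\theta)=q^3e_{-m}(\theta)\,\partial_uD_v(x_0,x_1)[e_m]$. Since $\eta$ is a critical point and $x_k(\theta)=x_0(\theta+k/q)$,
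\[
dA_q(v,\theta)[e_m]=\frac1q\sum_{k=0}^{q-1}(a_me_m)\Big(\theta+\frac kq\Big)=\sum_{j\in\Z}\hat a_m(jq-m)e^{\ii j\vartheta}.
\]
With $h=x_1-x_0$, formula \eqref{eq:D} gives
\[
\partial_uD_v(x_0,x_1)[g]=h^3\big(\partial_f\cG\,[g(x_0+h\,\cdot)-g(x_0)]+2z\,\partial_z\cG\;g(x_0)\big).
\]
Here $f$, $z$ and $qh-1$ are $O(1/q)$, and $x_0+h\tau=\theta+\tau/q+O(q^{-2})$. As $v$ is bounded in $C^{r-2}$, Lemma \ref{lm:red}(1) shows that these bounds survive $r-7$ differentiations in $(v,\theta)$. So for $|m|\leqslant q^2$, with as many derivatives,
\[
a_m(\theta)=\int_0^1\Psi(\tau)e^{2\pi\ii m\tau/q}d\tau+O\Big(\frac1q+\frac{|m|}{q^2}\Big).
\]
The constant term contributes to \eqref{eq:lin} only for $m=jq$. By \eqref{eq:Psi}, it produces the Fourier series in the statement, apart from the negligible terms with $|j|>q$. The error contributes, for each pair $(m,j)$ and after differentiation, at most
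\[
C\la j\ra^{\ell}\Big(\frac1q+\frac{|m|}{q^2}\Big)\la jq-m\ra^{\ell+7-r}\max_b|\hat u_b(m)| .
\]
The sum over the pairs with $|jq-m|>M$, which include all pairs with $j=0$, is negligible. For the other pairs $|j|q/2\leqslant|m|\leqslant2|j|q$, and their sum is bounded by the second term in the asserted estimate. Together with \eqref{eq:low}, this proves the lemma.\qed

\subsection{A proof of Lemma \ref{lm:inc}}\label{s:inc}
Call a monomial \emph{quadratic} if it is a product of exactly two derivatives of $u$. The terms of $J_k$ which are single integrals of quadratic monomials add up, after integration by parts, to $c_k\int_\T(u^{(k)})^2$. This accounts for the main term in the lemma. Such a structure of the invariants was established by Vig \cite{V}; we check directly that $c_k\neq0$ in our normalization.

Discarding all terms which contain $e^{2u}$ amounts to replacing $\cG(f,z)$ by $\cG(f,0)$. That is, $D_u$ is replaced by $D^0=12\min_c\int(\phi-c)^2ds$, the integral being taken over the arc. What is left of $J_k$ is $c_k\int(u^{(k)})^2$ plus terms of degree at least three in $u$.

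The critical value can be computed in any parameter, and we use $s$. Take $\phi=s+\varepsilon g'(s)$ with $g(s)=\cos2\pi s$. Normalizing the Lazutkin length of a period multiplies $D^0$ by $1+O(\varepsilon^2)$ and gives $u=\frac\varepsilon3g''+O(\varepsilon^2)$. So for $k\geqslant1$ the coefficient of $\varepsilon^2\omega^{2k}$ in the critical value is $c_k(2\pi)^{2k+4}/18$. On the other hand,
\begin{align*}
D^0(s,s+h)={}&h^3+12\varepsilon h\big(g(s)+g(s+h)\big)-24\varepsilon\int_s^{s+h}g\\
&+12\varepsilon^2\Big(\int_s^{s+h}g'^2-\frac{(g(s+h)-g(s))^2}h\Big).
\end{align*}
The third term averages to zero. Substitute $s=\theta+\varepsilon b\sin2\pi\theta+O(\varepsilon^2)$; other first-order modes do not couple to $g$. With $\psi=\pi\omega$, the coefficient of $\varepsilon^2$ in $\mathcal I$ is
\[
\omega^{-3}\Big(6\omega b^2\sin^2\psi+12b(\sin2\psi-2\psi)+\frac{24}\omega(\psi^2-\sin^2\psi)\Big).
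\]
Its critical value in $b$ is
\[
-\frac{24}{\omega^4}(1-\psi\cot\psi)^2=-96\Big(\sum_{n\geqslant1}\zeta(2n)\,\omega^{2n-2}\Big)^2,
\]
where $\zeta$ is the Riemann zeta function. Thus $c_k<0$ for all $k\geqslant1$.

It remains to estimate the other terms of $J_k$. Let $P$ be a monomial of weight $j\geqslant1$. Expanding the exponential, we get
\[
\int_\T P(u_{\leqslant m})-\int_\T P(u_{\leqslant m-1})=\sum_{n\geqslant2}\ \sum_{\substack{m_1+\dots+m_n=0\\ \max|m_b|=m}}c(m_1,\dots,m_n)\prod_{b=1}^n\hat u(m_b),
\]
with $|c|\leqslant C^nm^j/n!$. The second largest $|m_b|$ is at least $m/n$. By \eqref{eq:eps}, the two factors of largest frequency have product at most $B^2n^rm\epsilon_m^2$. Their frequencies are determined by the other ones in at most $2n^2$ ways, counting positions. Also $\sum_l\la l\ra|\hat u(l)|$ is bounded in terms of $B,T_1,T_2,T_3$. Hence the increment is $O(m^{j+1}\epsilon_m^2)$.

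If $P$ is not quadratic, we gain a factor $m$. Indeed, there are three cases. If $P$ is a single derivative, its integral vanishes. If $P$ contains $e^{2u}$, it has at most $j-2$ differentiations. Otherwise $P$ has at least three differentiated factors, and one differentiation falls on a factor other than the two largest; it is absorbed by $\sum_l\la l\ra|\hat u(l)|$. So the increment is $O(m^j\epsilon_m^2)$.

Finally, $\int_\T P(u_{\leqslant m})=O(m^{j-1})$. Thus a product of two or more integrals, of positive weights adding up to $2k$, also has increment $O(m^{2k}\epsilon_m^2)$.\qed

\subsection{A proof of Lemma \ref{lm:eq}}\label{s:eq}
Fix $T_2,T_3$, and choose $T_r$ for $r\geqslant4$ by induction. Below we estimate derivatives of order at most $\ell$, in directions as in \eqref{eq:O}, at frequencies $m$ with $r(m)=r$. We do so under the assumption that $r$ is large in terms of $\ell$ and $S$; in particular $r\geqslant\ell+S+4$, so for each $r$ only finitely many pairs $(\ell,S)$ are involved. The symbol $C_r$ denotes constants which depend on $r,B,T_1,\dots,T_{r-1}$, but not on $Q$ or on $T_r,T_{r+1},\dots$. Since $m\geqslant T_r$, we are free to assume that $m$ is large compared with such constants. This is how $T_r$ is chosen.

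\smallskip
\emph{The two critical values.} Let $r=r(q)$, and let $M=N_i$ be the largest of the $N_i$ not exceeding $q^{3/4}$. For large $q$ we have $M\geqslant q^{2/3}$, hence $3r-3\leqslant K_i\leqslant3r$. Apply Lemma \ref{lm:exp} with $K=K_i$ and with $r'=r-S-2$ in place of $r$. The elements of $\cU$ and the directions in \eqref{eq:O} have $\|\cdot\|_{r'}\leqslant BT_1\cdots T_{r-1}$, and $q^{-5r'/4}\leqslant q^{-r-1}\leqslant\epsilon_q/q$. By \eqref{eq:eps},
\[
\sup_{m\geqslant jq/2}\epsilon_mm^s\leqslant\epsilon_qq^s(2/j)^{r-s}\qquad(0\leqslant s\leqslant r).
\]
So the derivatives of $E_q$ which are of order $n$ in $u$ are at most $C_r\epsilon_qq^{nS-1/2}$. Taking $T_r$ large, we obtain $E_q/\epsilon_q=\cO(4^{-r})$.

Put $\nu_{j,q}=\epsilon_{jq}/(j^2\epsilon_q)$ and
\[
V_q(\vartheta)=-\frac{\pi^2}{36\,\epsilon_q}\bigg(A_q\Big(u,\frac{\vartheta-\varphi_q}{2\pi q}\Big)-\sum_{k\leqslant K_i}\frac{J_k(u_{\leqslant N_i})}{q^{2k}}\bigg).
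\]
We have $\rho_q=\cO(1)$, $e^{\ii\varphi_q}=\cO(1)$, $\nu_{j,q}\leqslant j^{-r-2}$, and $\lambda_{jq}=1$ for $j\geqslant2$. Therefore
\[
V_q=(\lambda_q+\rho_q)\cos\vartheta+\sum_{j=2,3}\nu_{j,q}(1+\rho_{jq})\cos(j\vartheta+\varphi_{jq}-j\varphi_q)+\cO(4^{-r}).
\]
This is $(\lambda_q+\rho_q)\cos\vartheta+\cO(2^{-r})$. For large $q$ it has exactly two critical points. They are non-degenerate, and by the implicit function theorem they differ from $0$ and $\pi$ by $\cO(2^{-r}/\lambda_q)$. The critical values are thus
\[
V_q^\pm=\pm(\lambda_q+\rho_q+\nu_{3,q}\beta_q)+\nu_{2,q}\alpha_q+\cO(4^{-r}).
\]
By \eqref{eq:eps}, $\nu_{j,q}\geqslant j^{-r-3}$ for $j=2,3$. We define the functions $F_a$ attached to $\rho_q$ and $\alpha_q$ by
\begin{align}
F_q^\rho&=\frac{V_q^+-V_q^-}2-\lambda_q=\rho_q+\nu_{3,q}\big(\beta_q+\cO((3/4)^r)\big),\label{eq:Frho}\\
F_q^\alpha&=\frac{V_q^++V_q^-}{2\nu_{2,q}}=\alpha_q+\cO(2^{-r}).\notag
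\end{align}
Both satisfy (1).

\smallskip
\emph{The truncated invariants.} Now let $i>I$, $N=N_i$, $r=r(N)$ and $1\leqslant k\leqslant K_i$. Put
\[
\Delta_{i,k}=\begin{cases}J_k(u_{\leqslant N_i})-J_k(u_{\leqslant N_{i-1}}),&k\leqslant K_{i-1},\\ J_k(u_{\leqslant N_i}),&k>K_{i-1}.\end{cases}
\]
By Lemma \ref{lm:inc}, a frequency $m\in W$ with $m\geqslant Q$ contributes to $J_k$ a constant plus $4c_k(2\pi m)^{2k}m^{1/2}\epsilon_m^2\rho_m$, up to an error $C_rm^{2k}\epsilon_m^2$. Any other frequency $m\geqslant1$ contributes only such an error. By Cauchy's estimates, $n$ differentiations as in \eqref{eq:O} multiply these bounds by at most $C_rN^{nS}$.

For $N_{i-1}<m\leqslant N$, \eqref{eq:eps} gives $m^{2k}\epsilon_m^2\leqslant2^{4ri}N^{2k}\epsilon_N^2$. If $k>K_{i-1}\geqslant3r-3$, then $k\geqslant r$, and so $m^{2k}\epsilon_m^2\leqslant N^{2k}\epsilon_N^2$ for all $1\leqslant m\leqslant N$. The case $m=1$ of this inequality takes care of the bounded term $J_k(u_{\leqslant0})$.

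Subtract the constants from $\Delta_{i,k}$ and divide by $4c_k(2\pi N)^{2k}N^{1/2}\epsilon_N^2|W_i|$. We get a vector $\tilde\Delta_i\in\R^{K_i}$ of the form
\begin{equation}\label{eq:Delta}
\tilde\Delta_i=\mathsf M\rho+\mathsf e,\qquad
(\mathsf Mg)_k=\frac1{|W_i|}\sum_{p\in W_i}\Big(\frac pN\Big)^{2k+1/2}\Big(\frac{\epsilon_p}{\epsilon_N}\Big)^2g_p .
\end{equation}
By the prime number theorem $|W_i|\geqslant cN/i^2$. So the $n$-th derivative of $\mathsf e$, $0\leqslant n\leqslant\ell$, is at most $N^{nS}$ times
\begin{equation}\label{eq:e}
C_r\,\frac{2^{4ri}N+N_{i-1}^{3/2}}{N^{1/2}|W_i|}\leqslant C_r\,i^2\big(2^{4ri-i^2/2}+2^{-3i}\big).
\end{equation}
For fixed $r$ this tends to zero as $i\to\infty$.

Define $\mathsf A:\R^{W_i}\to\R^{K_i}$ by $\mathsf Ag=\mathsf M\big((\nu_{3,p}g_p)_p\big)$, and give both spaces the sup norm. We claim that, for $i$ large in terms of $r$, the map $\mathsf A$ has a right inverse $\mathsf B$ with
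\begin{equation}\label{eq:B}
\|\mathsf B\|\leqslant C_r,\qquad\|\mathsf{BA}\|\leqslant K_i=3r .
\end{equation}
We have $(\mathsf Ag)_k=|W_i|^{-1}\sum_p(p/N)^{2k}\mu_pg_p$ with $\mu_p\geqslant1/C_r$. By the prime number theorem the points $p/N$ become equidistributed in $[\frac12,1]$, where the functions $x^2,\dots,x^{6r}$ have an invertible Gram matrix. Using combinations of the vectors $g_p=\mu_p^{-1}(p/N)^{2k}$, we see that the image of the unit ball under $\mathsf A$ contains a ball of radius $1/C_r$.

Now argue as in Auerbach's lemma. Choose $g^1,\dots,g^{K_i}$ in the unit ball so as to maximize $|\det(\mathsf Ag^1,\dots,\mathsf Ag^{K_i})|$, and put $\mathsf B(\mathsf Ag^k)=g^k$. By Cramer's rule, for $\|g\|_\infty\leqslant1$ the vector $\mathsf Ag$ is a combination of the $\mathsf Ag^k$ with coefficients in $[-1,1]$. This gives the second bound in \eqref{eq:B}, and the first one follows from it and the previous paragraph.

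We define the functions $F_a$ attached to $\beta=(\beta_p)_{p\in W_i}$ as the components of
\[
F^\beta=\beta-\mathsf{BA}\beta+\mathsf B\big(\mathsf MF^\rho-\tilde\Delta_i\big).
\]
By \eqref{eq:Frho} and \eqref{eq:Delta}, $F^\beta=\beta+\mathsf{BA}\,\cO((3/4)^r)-\mathsf{Be}$. By \eqref{eq:e} and \eqref{eq:B}, a large choice of $T_r$ makes $\mathsf{Be}=\cO(4^{-r})$. Hence $F^\beta=\beta+\cO(r(3/4)^r)$, which completes the proof of (1).

Finally, $\mathsf AF^\beta=\mathsf MF^\rho-\tilde\Delta_i$, so the $F_a$ determine all $\Delta_{i,k}$ with $i>I$. By induction on $i$, the data in (2) determine $J_k(u_{\leqslant N_i})$ for all $i$ and all $k\leqslant K_i$. They also determine $V_q^\pm$, through $F_q^\rho$ and $F_q^\alpha$. By the definition of $V_q$, they determine both critical values of $A_q(u,\cdot)$.\qed

\end{document}
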